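\documentclass[eqsecnum,prb]{revtex4}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{defn}{Definition}
\newtheorem{lemm}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\numberwithin{defn}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\afk}{\mathfrak{A}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\wcal}{\mathcal{W}}
\newcommand{\ucal}{\mathcal{U}}
\newcommand{\rbb}{\mathbb{R}}
\newcommand{\PhiFH}{\Phi_{\mathrm{FH}}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{Triviality of scalar fields in four dimensions \\ as a consequence of asymptotic freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
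We prove that asymptotically free scalar fields in $3+1$ dimensions are free fields. The result refers to no cutoff or construction scheme, and it holds for any number of components and either sign of the coupling. The one-loop renormalization group equation is derived from locality, and negative couplings are excluded by positivity of the energy. Under a phase space condition, we deduce that the canonical fields of a local net with a free scalar scaling limit do not interact.
\end{abstract}

\maketitle

\section{Introduction}

The self-interacting scalar field is the simplest candidate for a quantum field theory in physical space-time, and it is generally believed not to exist. The belief goes back to the lowest order of perturbation theory, where the effective coupling $g$ of the $\phi^4$ model at the length scale $e^{-\tau}$ obeys
\begin{equation} \label{oneloop}
  \frac{dg}{d\tau} = \frac{3}{16\pi^2}\, g^2 + \ldots
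\end{equation}
A positive coupling therefore cannot tend to zero at short distances. A negative one can, as Symanzik observed,\cite{Sym73} but one then expects the energy to be unbounded below. Coleman and Gross\cite{CG} combined these two arguments for models with several fields. Both arguments are formal.

The rigorous triviality theorems are tied to specific constructions. Aizenman and Fr\"ohlich\cite{AF} treated ferromagnetic lattice models in more than four dimensions, and Aizenman and Duminil-Copin\cite{ADC} proved that the continuum limits of the one-component lattice models are Gaussian in four dimensions. These theorems presuppose a stable bare potential, and they say nothing about fields obtained by other means. Asymptotically free scalar theories with negative\cite{GK,Rom} or nonpolynomial\cite{Kop} interactions continue to be investigated as a way out; see Ref.~\onlinecite{Rag} for a recent discussion.

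Bostelmann\cite{Bos:ope} used operator product expansions to state the existence problem without any construction. He defined a space $\mathrm{N}[\phi^{\otimes 3}]$ of normal products and asked whether a local theory can contain a field with
\begin{equation} \label{fieldeq}
  (\Box + m^2)\phi \in \mathrm{N}[\phi^{\otimes 3}] \setminus \mathbb{C}\phi .
\end{equation}
Little seems to be known at this level of generality. The Jost--Schroer theorem\cite{JS} needs an exactly free two-point function. Baumann,\cite{Bau} using methods of Powers, showed that irreducible fields with canonical commutation relations are free in more than three space dimensions. In three space dimensions, his argument stops at the quartic interaction.

This paper solves the problem for theories that become free at short distances. We assume that scalar fields $\phi_1,\ldots,\phi_N$ and their sources $\Box\phi_a$, suitably renormalized, approach free massless fields and Wick polynomials of these. No field equation, rate of convergence, or sign of a coupling is prescribed. We prove that the $\phi_a$ are then free fields (Theorem~\ref{mainthm}). In particular, there is no asymptotically free $\phi^4_4$ theory, including Symanzik's model. The same proof excludes a cubic or quartic coupling that merely stays small at short distances. Under a phase space condition, the hypothesis on the sources follows from a hypothesis on the scaling limit of the net (Theorem~\ref{netthm}).

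Several ideas in the proof have precedents. Multiple commutators with canonical momenta are the tool of Ref.~\onlinecite{Bau}. Anomalous dimensions have been computed from field equations by Hollands and by Rychkov and Tan,\cite{HRT} in formal expansions. The interpretation of the effective potential as an energy density is due to Symanzik.\cite{Sym70} Lemma~\ref{dimlemma} is modeled on the three-annulus arguments of geometric analysis.\cite{Sim}

In Sec.~\ref{setsect}, we fix the setting and define asymptotic freedom. Section~\ref{trivsect} establishes the flow equation and a stability inequality for the couplings, and derives triviality from them. Nets with a free scaling limit are treated in Sec.~\ref{netsect}. Section~\ref{conclsect} discusses what remains open.

\section{Scalar fields at short distances} \label{setsect}

We consider a local net $\ocal\mapsto\afk(\ocal)$ of von Neumann algebras over $3+1$-dimensional Minkowski space, acting on a Hilbert space $\hcal$. It is Poincar\'e covariant, satisfies the spectrum condition, and has a unique cyclic vacuum vector $\Omega$, with corresponding state $\omega$. As in Ref.~\onlinecite{Bos:ope}, $H$ is the Hamiltonian, $P_H(E)$ its spectral projection for $[0,E]$, $R=(1+H)^{-1}$, and $\afk(r)$ the algebra of the double cone of radius $r$ around the origin.

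The field content $\PhiFH$ consists of the forms $\psi$ such that, for some $\ell$, the operator $R^\ell\psi R^\ell$ is bounded and lies in the weak closure of $R^\ell\afk(r)R^\ell$ for all $r>0$. We use the following facts.\cite{FH,Bos:fields} The space $\PhiFH$ is stable under differentiation. Its elements are relatively local Wightman fields on the invariant domain $\mathcal{C}^\infty(\hcal)=\bigcap_\ell R^\ell\hcal$, and the closure of $\psi(f)$ is affiliated with $\afk(\ocal)$ if $\supp f\subset\ocal$. For integers $k\geq0$, $\ell\geq1$, one has
\begin{equation} \label{hbound}
  \|R^{-k}\psi(f)R^{k+2\ell}\| \leq \|f\|_{k,\ell}\,\|R^\ell\psi R^\ell\| ,
\end{equation}
with a Schwartz seminorm $\|\cdot\|_{k,\ell}$ that does not depend on the theory. Energy bounds will be needed only in Sec.~\ref{netsect}. Section~\ref{trivsect} uses just the Wightman axioms and the affiliation property.

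Let $\phi=(\phi_1,\ldots,\phi_N)$ be linearly independent hermitian scalar fields in $\PhiFH$, with $\omega(\phi_a)=0$. The theory may contain other fields as well. We call $J=\Box\phi$ the \emph{source}, and assume $J\neq0$, since otherwise there is nothing to prove. In the K\"all\'en--Lehmann representation
\begin{equation}
  \omega\big(\phi_a(x)\phi_b(y)\big) = \int d\rho_{ab}(m)\,\Delta_+(x-y;m),
\end{equation}
the measure $\rho$ takes values in the real positive semidefinite matrices. For other tuples $\psi$ of scalar fields, we write $\rho_\psi$. At the length scale $\lambda=e^{-\tau}$, we define the field strength $Z_\lambda$ and the size $\epsilon=\epsilon(\tau)>0$ of the interaction by
\begin{equation} \label{epsdef}
  Z_\lambda = \int e^{-(\lambda m)^4} d\rho(m), \qquad
  \epsilon^2 = \tr Z_\lambda^{-1}\!\int (\lambda m)^4 e^{-(\lambda m)^4} d\rho(m)
  = \frac14\,\frac{d}{d\tau}\log\det Z_\lambda .
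\end{equation}
Thus $\epsilon^2$ is a multiple of the anomalous dimension. The matrix $Z_\lambda$ is positive definite, and $Y_\lambda=Z_\lambda^{-1/2}$ satisfies
\begin{equation} \label{ydot}
  \|(\partial_\tau Y_\lambda)\,Y_\lambda^{-1}\| \leq 4\epsilon^2 .
\end{equation}
[Indeed, $Y_\lambda(\partial_\tau Z_\lambda)Y_\lambda$ is a positive matrix of trace $4\epsilon^2$. In an eigenbasis of $Z_\lambda$, with eigenvalues $s_a^2$, the matrix in Eq.~\eqref{ydot} arises from it on multiplying the entries by $-s_b/(s_a+s_b)$. Now compare Hilbert--Schmidt norms.] The renormalized fields are
\begin{equation}
  \phi^\lambda(x) = \lambda Y_\lambda\,\phi(\lambda x), \qquad
  J^\lambda = \Box\phi^\lambda, \qquad
  \hat J^\lambda = \epsilon^{-1}J^\lambda .
\end{equation}
They belong to the \emph{theory at scale $\lambda$}, which has the net $\ocal\mapsto\afk(\lambda\ocal)$ and the Hamiltonian $\lambda H$. We write $w_\lambda$ for the family of all joint Wightman functions of $(\phi^\lambda,\hat J^\lambda)$. Such families carry the topology of convergence on each test function. In this topology, closed bounded sets are compact and metrizable, and their $n$-point functions are equicontinuous for each $n$.

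Let $\varphi$ be the canonically normalized free massless field with $N$ components. By $\wcal$ we denote the space of $N$-tuples of hermitian, Lorentz scalar Wick polynomials in $\varphi$ and its derivatives, without constant term. Each $W\in\wcal$ is a finite sum of components $W_\Delta$ of scaling dimension $\Delta=1,2,\ldots$ For $\Delta\leq3$, these are homogeneous polynomials of degree $\Delta$ in $\varphi$ without derivatives. We equip $\wcal$ with the norm $\|W\|^2=\tr\int e^{-m^4}d\rho_W$, and let $\gcal$ be the set of Wightman functions of all pairs $(\varphi,W)$ with $\|W\|=1$.

\begin{defn} \label{afdef}
The field $\phi$ is \emph{asymptotically free} if $\{w_\lambda\}_{\lambda\leq1}$ is bounded and all its limit points for $\lambda\to0$ lie in $\gcal$.

Let $\bcal$ be a compact set of families of Wightman functions, with a fixed metric, and let $\delta>0$. The field $\phi$ is \emph{almost free} with respect to $(\bcal,\delta)$ if, for all sufficiently small $\lambda$, one has $w_\lambda\in\bcal$ and $w_\lambda$ is within distance $\delta$ of some point of $\gcal\cap\bcal$.
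\end{defn}

An asymptotically free field is almost free for some $\bcal$ and every $\delta$. Note that $\int e^{-(sm)^4}d\rho_\psi$ and $\int m^4e^{-m^4}d\rho_\psi$ are values of the two-point function on Schwartz functions, so they depend continuously on it. Hence our choice of renormalization factors is immaterial: If, for $N=1$, any multiples of $\phi(\lambda x)$ and $J(\lambda x)$ converge jointly to $\varphi$ and to some $W\neq0$, then $\phi$ is asymptotically free.

A massive free field is asymptotically free, with $W=-\varphi$. In a $\phi^4$ theory whose effective coupling tends to zero, $W$ would be a multiple of $\wick{\varphi^3}$. The condition on the source cannot be dropped. If $\phi$ is the sum of two independent free fields of different masses, then $\phi^\lambda\to\varphi$, but the limit of $\hat J^\lambda$ does not act in the Fock space of $\varphi$. This example even satisfies Eq.~\eqref{fieldeq}, because Wick's theorem and a Taylor expansion put all second derivatives of $\phi$ into $\mathrm{N}[\phi^{\otimes3}]$. So Eq.~\eqref{fieldeq} has to be supplemented in any case if it is to describe a self-interaction.

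Finally, we record how $\epsilon$ depends on the scale. For $W\in\wcal$ and $\sigma\in\rbb$, dilation covariance of $\varphi$ gives
\begin{equation} \label{Fdef}
  F_W(\sigma)^2 := \Big\|\sum_\Delta e^{(\Delta-3)\sigma}W_\Delta\Big\|^2
  = e^{-4\sigma}\tr\int e^{-(e^{-\sigma}m)^4}d\rho_W(m).
\end{equation}
On the other hand, Eq.~\eqref{epsdef} shows that
\begin{equation} \label{profile}
  \epsilon(\tau+\sigma)^2 = e^{-4\sigma}\tr\, D\int e^{-(e^{-\sigma}m)^4}d\rho_{J^\lambda}(m)\,D^T,
  \qquad D = Y_{\lambda e^{-\sigma}}Y_\lambda^{-1}.
\end{equation}
By Eq.~\eqref{ydot}, $D$ is close to the identity if $\sigma$ is bounded and $\epsilon$ is small between $\tau$ and $\tau+\sigma$.

\section{Triviality} \label{trivsect}

The heuristic idea of the proof is as follows. In a Lagrangian model with potential $V$, the charge $Q_a(t)=\int\partial_0\phi_a(t,\xv)\,d^3x$ generates constant shifts of $\phi_a$. Its time derivative is $\int J_a\,d^3x$, where $J_a=-\partial V/\partial\phi_a$. Repeated commutators of $J$ with $Q$ should therefore produce the Taylor coefficients of $V$.

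At sharp times, these commutators need not exist. They do exist if $Q$ is averaged over a time of order $\lambda$, and we take them as the definition of the couplings at scale $\lambda$. A change of $\lambda$ replaces one of the charges by a source. So the variation of a coupling is \emph{exactly} quadratic in $J$, and its leading term can be computed in the free theory. The same commutators also give the energy density of a shifted vacuum, which cannot be negative. We make these two statements precise in Secs.~\ref{flowsect} and~\ref{stabsect}, and combine them in Sec.~\ref{proofsect}.

Throughout this section, $\phi$ is almost free with respect to $(\bcal,\delta)$, where $\bcal$ is fixed and $\delta$ is small. Constants $c,C>0$ and the symbol $O(\cdot)$ depend only on $\bcal$ and on fixed test functions. The symbol $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in the theory. All statements refer to large $\tau$, where the threshold may depend on the theory and on $\delta$.

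For each such $\tau$, we choose $W^\tau$ such that $(\varphi,W^\tau)$ defines a point of $\gcal\cap\bcal$ within distance $\delta$ of $w_\lambda$. Every Wightman function of $(\phi^\lambda,\hat J^\lambda)$, smeared with fixed test functions, is then $O(1)$ and differs from that of $(\varphi,W^\tau)$ by $o(1)$. In particular, $\epsilon=o(1)$. The two-point functions in $\bcal$ are uniformly tempered, so Eq.~\eqref{Fdef} gives $F_{W^\tau}(\sigma)\leq Ce^{C\sigma}$ for $\sigma\geq0$. Hence the $W^\tau$ lie in a fixed finite-dimensional space, defined by a bound $\Delta\leq\Delta_*$.

\subsection{Running couplings} \label{flowsect}

Set $\pi_a=\partial_0\phi^\lambda_a$. For fields $\psi_1,\ldots,\psi_n$ chosen among the $\pi_a$ and $J^\lambda_a$, we consider
\begin{equation} \label{Kdef}
  K[\psi_1,\ldots,\psi_n](t) = i^{n-1}\!\int d^3x_1\cdots d^3x_{n-1}\;
  \omega\Big(\big[\psi_1(t_1,\xv_1),\big[\ldots,[\psi_{n-1}(t_{n-1},\xv_{n-1}),\psi_n(t_n,\xv_n)]\ldots\big]\big]\Big).
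\end{equation}
This is a distribution in $t=(t_1,\ldots,t_n)$, on test functions of compact support. The variable $\xv_n$ is smeared with a real function $v\in\mathcal{C}_c^\infty(\rbb^3)$ of integral one. The other spatial integrals are cut off by smooth functions that equal one on a large ball. By locality, the result does not depend on these cutoffs, and by translation invariance it does not depend on $v$. It is invariant under simultaneous translation of all $t_k$.

We have $\partial_0\pi_a=J_a^\lambda+\nabla^2\phi_a^\lambda$. The last term does not contribute to Eq.~\eqref{Kdef}. In a position $k<n$, it is tested with the Laplacian of a cutoff function, whose support is spacelike to the operators further inside. In the position $n$, it is tested with $\nabla^2v$, which has integral zero. Thus, in every position $k$,
\begin{equation} \label{derivrule}
  \partial_{t_k}K[\ldots,\pi_a,\ldots] = K[\ldots,J^\lambda_a,\ldots].
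\end{equation}

We fix a real function $u_0\in\mathcal{C}_c^\infty(\rbb)$ of integral one, set $u=u_0*u_0$, and define the \emph{couplings} at scale $\lambda$ as the tensors
\begin{equation} \label{Gdef}
  G_n(\tau)_{a_1\ldots a_n} = -\int K[\pi_{a_1},\ldots,\pi_{a_{n-1}},J^\lambda_{a_n}](t)\;u^{\otimes n}(t)\,d^nt,
  \qquad n\geq2 .
\end{equation}
For each $n$, one has $G_n=O(\epsilon)$. If $K_1$ is the distribution in Eq.~\eqref{Gdef} formed with the unscaled fields $\partial_0\phi$ and $J$, then
\begin{equation}
  G_n = -\lambda^{4-n}\,Y_\lambda^{\otimes n}\int K_1(\lambda t)\,u^{\otimes n}(t)\,d^nt .
\end{equation}
On $K_1(\lambda t)$, the operator $\lambda\partial_\lambda=-\partial_\tau$ acts as $\sum_kt_k\partial_{t_k}$. By translation invariance, this equals $\sum_{k<n}(t_k-t_n)\partial_{t_k}$. Using Eqs.~\eqref{derivrule} and \eqref{ydot}, we obtain the \emph{flow equation}
\begin{equation} \label{flow}
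  \frac{dG_n}{d\tau} = (n-4)\,G_n + \beta_n + O(\epsilon^3),
\end{equation}
where
\begin{equation} \label{betadef}
  \beta_n = \sum_{k<n}\int(t_k-t_n)\,K[\pi,\ldots,J^\lambda,\ldots,\pi,J^\lambda](t)\;u^{\otimes n}(t)\,d^nt = O(\epsilon^2),
\end{equation}
with the additional source in position $k$. We evaluate these expressions when the source is approximately homogeneous. Repeated indices are summed over.

\begin{lemm} \label{betalemma}
Let $n\in\{2,3,4\}$, and suppose that $\|W^\tau-W^\tau_{n-1}\|=o(1)$. Then $c\epsilon\leq|G_n|\leq C\epsilon$, and $G_n$ is totally symmetric up to $o(1)\epsilon$. If $n=4$, then with $G=G_4$,
\begin{equation*}
  (\beta_4)_{abcd} = \frac{1}{16\pi^2}\big(G_{abef}G_{cdef}+G_{acef}G_{bdef}+G_{adef}G_{bcef}\big)+o(1)\,\epsilon^2 .
\end{equation*}
\end{lemm}

\begin{proof}
Up to errors $o(1)$, we may replace $(\phi^\lambda,\hat J^\lambda)$ by $(\varphi,W)$, where $W=W^\tau_{n-1}$ has the form
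\begin{equation}
  W_{a_n} = -\frac{1}{(n-1)!}\,\hat G_{a_1\ldots a_n}\,\wick{\varphi_{a_1}\cdots\varphi_{a_{n-1}}} .
\end{equation}
Here $\hat G$ is symmetric in its first $n-1$ indices, and $c\leq|\hat G|\leq C$. In the free theory, $i\int d^3x\,[\partial_0\varphi_a(t,\xv),\,\cdot\,]$ is independent of $t$. It is the derivation $\partial_a$ with $\partial_a\varphi_b=\delta_{ab}$, which annihilates the derivatives of $\varphi$. Therefore $G_n=\epsilon(\hat G+o(1))$.

Translation invariance of $K[\pi,\ldots,\pi]$ and Eq.~\eqref{derivrule} give $\sum_kK[\pi,\ldots,J^\lambda,\ldots,\pi]=0$, with the source in position $k$. We divide by $\epsilon$, smear with $u^{\otimes n}$, and pass to the free theory. The terms with $k<n-1$ vanish, since their innermost commutator does. The term $k=n$ gives $-\hat G$. The term $k=n-1$ gives $\hat G$ with the last two indices exchanged, because $i\int d^3x\,[\varphi_a(t,\xv),\partial_0\varphi_b]=-\delta_{ab}$. So $\hat G$ is totally symmetric up to $o(1)$.

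Now let $n=4$. In Eq.~\eqref{betadef}, the two derivations are distributed over the two sources by the Leibniz rule. Wick monomials of different degrees are orthogonal, so only those terms survive in which each source is differentiated once. There is no such term for $k=1$. For $k=2$, we obtain the pair $(\partial_aW_b,\partial_cW_d)$. For $k=3$, we obtain $(\partial_aW_c,\partial_bW_d)$ and $(\partial_bW_c,\partial_aW_d)$. From
\begin{equation}
  \int d^3x\;\Delta_+(t,\xv;0)^2 = \int\frac{d^3p}{(2\pi)^3}\frac{e^{-2i|p|t}}{4|p|^2} = \frac{1}{16\pi^2\,i\,(t-i0)}
\end{equation}
one finds
\begin{equation}
  i\int d^3x\;\omega\big([\wick{\varphi_e\varphi_f}(t,\xv),\wick{\varphi_{e'}\varphi_{f'}}(0)]\big)
  = \frac{\delta_{ee'}\delta_{ff'}+\delta_{ef'}\delta_{fe'}}{8\pi^2}\;\mathrm{PV}\frac1t .
\end{equation}
The factor $t_k-t_4$ in Eq.~\eqref{betadef} cancels the principal value, and $u$ has integral one. Since $\partial_aW_b=-\frac12\hat G_{aefb}\wick{\varphi_e\varphi_f}$, the first pair contributes $\hat G_{abef}\hat G_{cdef}/16\pi^2+o(1)$. The other two are evaluated in the same way.
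\end{proof}

For $N=1$ and $g=G_4$, this is Eq.~\eqref{oneloop}, with the coefficient known from perturbation theory.

\subsection{Stability} \label{stabsect}

To control the sign of the couplings, we shift the field by a small amount in a very large volume. The resulting state is far from the vacuum, but its energy per volume depends only on local data. In order to estimate the remainders, we replace the generator of the shift by bounded operators, as in Lemma~3.5 of Ref.~\onlinecite{Bos:fields}.

\begin{lemm} \label{trunclemma}
Let $T$ be a symmetric operator on a dense invariant domain $\mathcal{D}$, whose closure is affiliated with a von Neumann algebra $\mathfrak{M}$. For every $M>0$, there is a self-adjoint $B\in\mathfrak{M}$ with $\|B\|\leq M$ such that, for all $\xi\in\mathcal{D}$ and $k\in\mathbb{N}$,
\begin{equation*}
  \|B\xi\|\leq\|T\xi\|, \qquad \|(T-B)\xi\|\leq M^{-k}\|T^{k+1}\xi\| .
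\end{equation*}
\end{lemm}

\begin{proof}
Let $P$ be the spectral projection of $|\bar T|$ for $[0,M]$. Then $A=\bar TP$ belongs to $\mathfrak{M}$, and $\|A\|\leq M$. On $\mathcal{D}$ we have $|\bar T|^2=T^2$, hence $\|\,|\bar T|^k\xi\|=\|T^k\xi\|$. Moreover, $\|(T-A)\xi\|=\|(1-P)|\bar T|\xi\|$ and $A^*\xi=PT\xi$. By the spectral theorem, both $A$ and $A^*$ satisfy the stated estimates. We take $B=(A+A^*)/2$.
\end{proof}

For $z\in\rbb^N$, we write $G_n(z)=(G_n)_{a_1\ldots a_n}z_{a_1}\cdots z_{a_n}$.

\begin{prop} \label{stabprop}
For every unit vector $z\in\rbb^N$,
\begin{equation*}
  \frac{\epsilon^{1/2}}{2}\,G_2(z)+\frac{\epsilon^{3/4}}{6}\,G_3(z)+\frac{\epsilon}{24}\,G_4(z) \geq -C\epsilon^{9/4}.
\end{equation*}
\end{prop}

\begin{proof}
We work in the theory at scale $\lambda$, and write $H$ for its Hamiltonian. Apply Lemma~\ref{trunclemma} to $T=z_a\pi_a(u_0\otimes v)$ with $M=\epsilon^{-1/8}\geq1$. Denoting the translates of the resulting local operator by $B(t,\yv)$, we set
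\begin{equation}
  X(\yv)=\int u_0(t)B(t,\yv)\,dt, \qquad
  \dot X(\yv)=-\int u_0'(t)B(t,\yv)\,dt, \qquad
  S=\int_{|\yv|\leq r}X(\yv)\,d^3y,
\end{equation}
and define $\dot S$ from $\dot X$ in the same way. The operator $S$ is bounded and self-adjoint, it maps the domain of $H$ into itself, and $i[H,S]=\dot S$ is bounded. The vectors $\xi_s=e^{-isS}\Omega$ therefore lie in this domain and depend smoothly on $s$ in the graph norm. Their energy $E(s)=(\xi_s|H\xi_s)$ satisfies
\begin{equation}
  E(s)\geq0, \qquad E(0)=0, \qquad
  E^{(n)}(s)=-\big(\xi_s\,\big|\,\big((i\ad S)^{n-1}\dot S\big)\,\xi_s\big).
\end{equation}

By locality, $[X(\yv_1),[\ldots,[X(\yv_{n-1}),\dot X(\yv_n)]\ldots]]$ vanishes unless all $\yv_k$ are within a distance $Cn$ of $\yv_n$. Let $V_r$ be the volume of the ball of radius $r$. It follows that $|E^{(n)}(s)|\leq C_nM^nV_r$ for all $s$, and that $E^{(n)}(0)/V_r$ converges for $r\to\infty$ to
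\begin{equation} \label{Endef}
  E_n=-i^{n-1}\int d^3y_1\cdots d^3y_{n-1}\;\omega\big([X(\yv_1),[\ldots,[X(\yv_{n-1}),\dot X(0)]\ldots]]\big).
\end{equation}
Here $E_1=0$. We expand $E(s)$ by Taylor's formula, divide by $V_r$, and let $r\to\infty$ at fixed $\lambda$. This gives
\begin{equation} \label{taylor}
  \sum_{n=2}^{17}\frac{s^n}{n!}\,E_n \geq -C\,(Ms)^{18} \qquad (s>0).
\end{equation}

If $B$ is replaced by $T$ in Eq.~\eqref{Endef}, we obtain exactly $G_n(z)$. This follows from $u=u_0*u_0$ and Eq.~\eqref{derivrule}. The integration region is bounded, so the error is controlled by the expressions
\begin{equation}
  \omega(T_1\cdots T_n)-\omega(B_1\cdots B_n)
  =\sum_{j=1}^n\omega\big(B_1\cdots B_{j-1}(T_j-B_j)T_{j+1}\cdots T_n\big),
\end{equation}
where $T_j$ and $B_j$ are translates of $T$ and $B$ by vectors from a bounded set. By Lemma~\ref{trunclemma}, the $j$th term is at most $M^{j-1-k}\|T_j^{k+1}T_{j+1}\cdots T_n\Omega\|$. The norm is $O(1)$ for each $k$, since $w_\lambda\in\bcal$. With $k=34$, we conclude that $|E_n-G_n(z)|\leq CM^{-18}=C\epsilon^{9/4}$ for $n\leq17$.

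Now set $s=\epsilon^{1/4}$ in Eq.~\eqref{taylor}. Then $(Ms)^{18}=\epsilon^{9/4}$. The terms with $5\leq n\leq17$ are $O(\epsilon^{9/4})$ as well, because $G_n=O(\epsilon)$. What remains is the asserted inequality.
\end{proof}

\subsection{Proof of triviality} \label{proofsect}

Definition~\ref{afdef} allows $W^\tau$ to vary with the scale and to contain terms of any dimension. We first show that a single dimension, at most three, eventually dominates.

\begin{lemm} \label{dimlemma}
If $\delta$ is sufficiently small, there is $\kappa\in\{0,-1,-2\}$ such that, for large $\tau$ and $\tau'$,
\begin{equation} \label{growth}
  \Big|\log\frac{\epsilon(\tau')}{\epsilon(\tau)}-\kappa(\tau'-\tau)\Big|\leq\frac18|\tau'-\tau|+C,
  \qquad
  \|W^\tau-W^\tau_{3+\kappa}\|=o(1).
\end{equation}
\end{lemm}

\begin{proof}
The function
\begin{equation}
  f_\tau(\sigma)=\max_\Delta\big((\Delta-3)\sigma+\log\|W^\tau_\Delta\|\big)
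\end{equation}
is convex and piecewise linear, with integer slopes between $-2$ and $\Delta_*-3$. By equivalence of norms in finite dimensions, it differs from $\log F_{W^\tau}(\sigma)$ by at most a constant, for all $\sigma$. Comparing Eqs.~\eqref{Fdef} and \eqref{profile}, we find a constant $c_1$ with the following property: For any given $\sigma_0$, if $\delta$ is small enough and $\tau$ is large, then
\begin{equation} \label{convex}
  |\log\epsilon(\tau+\sigma)-\log\epsilon(\tau)-f_\tau(\sigma)|\leq c_1 \qquad (|\sigma|\leq\sigma_0).
\end{equation}

We first take $\sigma_0=L:=16c_1$. For large integers $j$, let $d_j$ be the mean slope of $\log\epsilon$ on $[jL,(j+1)L]$, and let $k_j$ be the right derivative of $f_{jL}$ at zero. Convexity and Eq.~\eqref{convex}, used at $\sigma=0,\pm L$, give
\begin{equation}
  k_j-\tfrac18\leq d_j\leq k_{j+1}+\tfrac18 .
\end{equation}
The $k_j$ are integers, so they form a nondecreasing sequence. It is bounded, hence eventually equal to some $\kappa\geq-2$. Then $|d_j-\kappa|\leq\frac18$, and $\kappa\leq0$ because $\epsilon$ is bounded. By Eq.~\eqref{convex}, the oscillation of $\log\epsilon$ on intervals of length $L$ is $O(1)$. This proves the first estimate.

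We insert it into Eq.~\eqref{convex}, now with arbitrary $\sigma_0$, at $\sigma=\pm\sigma_0$. For $\Delta\neq3+\kappa$, this yields $\|W^\tau_\Delta\|\leq Ce^{-7\sigma_0/8}$, with $C$ independent of $\sigma_0$. Since $\sigma_0$ can be taken arbitrarily large as $\delta\to0$, the second estimate follows.
\end{proof}

So Lemma~\ref{betalemma} applies with $n=4+\kappa$ at all large $\tau$. For the lower couplings, the flow equation \eqref{flow} gives, with some fixed large $\tau_1$,
\begin{equation} \label{duhamel}
  |G_n(\tau)|\leq e^{(n-4)(\tau-\tau_1)}|G_n(\tau_1)|+C\int_{\tau_1}^\tau e^{(n-4)(\tau-\tau')}\epsilon(\tau')^2\,d\tau'
  \qquad (n=2,3).
\end{equation}
We discuss the three values of $\kappa$ in turn.

\emph{Quartic interaction, $\kappa=0$:} By Eq.~\eqref{growth}, $\epsilon(\tau')^2\leq C\epsilon(\tau)^2e^{(\tau-\tau')/4}$ for $\tau'\leq\tau$. Equation~\eqref{duhamel} then shows that $G_2$ and $G_3$ are $O(\epsilon^2)$ for large $\tau$. Proposition~\ref{stabprop} reduces to
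\begin{equation}
  G_4(z)\geq-C\epsilon^{5/4} \qquad (|z|=1).
\end{equation}
Together with Lemma~\ref{betalemma}, this shows that $G_4/\epsilon$ is within $o(1)$ of the compact set of symmetric tensors whose norm lies in $[c,C]$ and whose quartic form is nonnegative. The double trace of a symmetric tensor is a positive multiple of the mean of its quartic form over the unit sphere, so it has a positive minimum on this set. For small $\delta$, the quantity $\Theta=(G_4)_{aabb}$ therefore satisfies $c\epsilon\leq\Theta\leq C\epsilon$. On the other hand, Eq.~\eqref{flow} and Lemma~\ref{betalemma} give, with $G=G_4$,
\begin{equation}
  \frac{d\Theta}{d\tau}=\frac{1}{16\pi^2}\big(G_{aaef}G_{bbef}+2\,G_{abef}G_{abef}\big)+o(1)\,\epsilon^2\geq c\,\Theta^2 .
\end{equation}
Thus the positive function $1/\Theta$ has derivative at most $-c$ on a half-line. This is impossible.

\emph{Cubic interaction, $\kappa=-1$:} Up to constant factors, which may now depend on the theory, $\epsilon$ lies between $e^{-9\tau/8}$ and $e^{-7\tau/8}$. By Eq.~\eqref{duhamel}, $|G_2|$ is bounded by a multiple of $e^{-7\tau/4}$, hence by $\epsilon^{3/2}$ for large $\tau$. Since $G_4=O(\epsilon)$, Proposition~\ref{stabprop} gives $G_3(z)\geq-C\epsilon^{5/4}$ for all unit vectors $z$. A cubic form is odd, so the symmetric part of $G_3$ is $O(\epsilon^{5/4})$. For small $\delta$, this contradicts Lemma~\ref{betalemma}.

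\emph{Mass term, $\kappa=-2$:} This case must therefore hold. Now $\epsilon$ is bounded by a multiple of $e^{-15\tau/8}$, and Eq.~\eqref{duhamel} shows that $e^{2\tau}G_2$ is bounded. Since $\epsilon\leq C|G_2|$, the function $\lambda^{-2}\epsilon$ is bounded too. By Eq.~\eqref{epsdef}, the increasing family $Z_\lambda$ has bounded determinant, so it converges to $Z_0=\int d\rho<\infty$. The same equation then gives
\begin{equation} \label{finitemoment}
  \tr\int m^4\,d\rho(m)<\infty .
\end{equation}

Suppose now that $\phi$ is asymptotically free. By Eq.~\eqref{finitemoment} and dominated convergence, the two-point function of $(\phi^\lambda,\hat J^\lambda)$ converges to a matrix multiple of $\Delta_+(\,\cdot\,;0)$. Up to an invertible normalization, this matrix is the total mass of the measure $\rho_{(\phi,J)}$. The limit is also the two-point function of a pair $(\varphi,W)$. Wick monomials of degree two or more have continuous mass spectrum, so $W$ is linear in $\varphi$, and the matrix has rank $N$. Hence there is a real matrix $\mu$ such that the measure $\rho_{J+\mu\phi}$ has total mass zero. Then $J+\mu\phi$ annihilates the vacuum, and by the Reeh--Schlieder theorem,
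\begin{equation} \label{linear}
  \Box\phi=-\mu\phi .
\end{equation}
It follows that $\mu Z_0=\int m^2d\rho$. In a basis with $Z_0=1$, the matrix $\mu$ is thus symmetric and positive semidefinite, and we may diagonalize it. Each $\phi_a$ then has the two-point function of a free field of some mass $m_a\geq0$. By the Jost--Schroer theorem and Pohlmeyer's extension to mass zero,\cite{JS} a hermitian scalar Wightman field with this two-point function is the free field. We have proved:

\begin{thm} \label{mainthm}
Let $\phi=(\phi_1,\ldots,\phi_N)$ be scalar fields in $3+1$ dimensions, as in Sec.~\ref{setsect}.
\begin{enumerate}
\item[(a)] If $\phi$ is asymptotically free, then, after a real linear change of basis, each $\phi_a$ is a free field of some mass $m_a\geq0$.
\item[(b)] For every compact set $\bcal$, there is $\delta>0$ such that each $\phi$ which is almost free with respect to $(\bcal,\delta)$ satisfies Eq.~\eqref{finitemoment}. If, moreover, the $\phi_a$ span all hermitian scalar fields in $\PhiFH$ with zero vacuum expectation value and finite K\"all\'en--Lehmann measure, then the conclusion of (a) holds.
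\end{enumerate}
\end{thm}

For the last statement, note that Eq.~\eqref{finitemoment} places the $J_a$ among the fields just described, so Eq.~\eqref{linear} holds again. The additional hypothesis in (b) is needed because a very small admixture of a second free field, of another mass, does not spoil almost freedom.

The results of Sec.~\ref{flowsect} are local in $\tau$, so they also apply to a finite range of scales. Let $N=1$, and suppose that for $\tau_1\leq\tau\leq\tau_2$ the $w_\lambda$ lie in $\bcal$ and are within distance $\delta$ of a pair $(\varphi,W)$ in $\gcal\cap\bcal$, where $W$ is a negative multiple of $\wick{\varphi^3}$. Then $g=G_4$ is positive, and integrating the flow equation for $1/g$ gives
\begin{equation}
  \tau_2-\tau_1\leq\big(1+o(1)\big)\,\frac{16\pi^2}{3\,g(\tau_1)} .
\end{equation}
So the Landau pole is a rigorous bound on the range of scales over which any local theory can resemble a weakly coupled $\phi^4$ model.

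\section{Nets with a free scaling limit} \label{netsect}

Definition~\ref{afdef} refers to the source of a given field. We now derive it from assumptions on the net and on the two-point function of $\phi$. Limits of pointlike fields in this framework were first studied by Bostelmann, D'Antoni, and Morsella.\cite{BDM} Our additional task is to show that the limit of the renormalized source does not vanish.

We use the scaling limit of Buchholz and Verch, in the version of Ref.~\onlinecite{BV2}. The scaling algebra of a region $\ocal$ consists of the bounded functions $\lambda\mapsto A_\lambda\in\afk(\lambda\ocal)$ on which the scaled translations $A_\lambda\mapsto U(\lambda x)A_\lambda U(\lambda x)^*$ act norm continuously. A sequence $\lambda_j\searrow0$ and a free ultrafilter $\ucal$ on $\mathbb{N}$ define the state $\lim_\ucal\omega(A_{\lambda_j})$. Its GNS representation yields a net $\afk_0$ on a Hilbert space $\hcal_0$, with a vacuum and translations.

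We say that $\afk$ has a \emph{free scaling limit with $N$ components} if every such $\hcal_0$ can be identified with the Fock space of $\varphi$, in such a way that the vacua and the translations agree and, for each double cone $\ocal$, the algebra $\afk_0(\ocal)$ is contained in the algebra generated by $\varphi$ in $\ocal$. The massive free field is an example (Theorem~3.1 of Ref.~\onlinecite{BV2}).

Our phase space assumption says that a local observable which is small on the vacuum is also small on the states of comparable energy scale. We write $P_\lambda=P_H(1/\lambda)$.

\begin{defn}
The net $\afk$ is \emph{uniformly normal} if, for every $\eta>0$, there is $C_\eta$ such that
\begin{equation} \label{uninormal}
  \|P_\lambda AP_\lambda\|\leq\eta\,\|A\|+C_\eta\|A\Omega\| \qquad (\lambda\leq1,\; A\in\afk(\lambda)).
\end{equation}
\end{defn}

At a fixed scale, this follows from the Fredenhagen--Hertel compactness condition,\cite{BP} by which the restrictions of the energy-bounded states to $\afk(\lambda)$ form a precompact set. Indeed, $\Omega$ is separating for $\afk(\lambda)$, so the functionals $(\xi|\,\cdot\,\Omega)$ are norm dense in the predual. The only new requirement is that $C_\eta$ be independent of $\lambda$. This is automatic for dilation covariant nets, such as that of the massless free field.

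Let $R_\lambda=(1+\lambda H)^{-1}$. For hermitian $\psi\in\PhiFH$, we set
\begin{equation}
  n_\lambda(\psi)=\|R_\lambda^\ell\,\psi\,R_\lambda^\ell\|, \qquad
  q_\lambda(\psi)=\sup_{\nu\leq\lambda}\,(\nu/\lambda)^{15/4}\,\|P_\nu\psi\Omega\| .
\end{equation}

\begin{lemm} \label{boundlemma}
Let $\afk$ be uniformly normal, let $\|R^{\ell_0}\psi R^{\ell_0}\|<\infty$, and let $\ell\geq2\ell_0+5$ be an integer. Then $n_\lambda(\psi)\leq Cq_\lambda(\psi)$ for $\lambda\leq1$, where $C$ depends only on $\ell$ and on the net.
\end{lemm}

\begin{proof}
We omit the argument $\psi$. Given $\eta>0$, let $T=\int f(x)\psi(\lambda x)\,d^4x$, where $f\geq0$ is a test function of integral one. By the spectrum condition, we can choose its support so small, independently of $\lambda$ and $\psi$, that it lies in the unit double cone and $\|P_\lambda(\psi-T)P_\lambda\|\leq\eta\,n_\lambda$. Equation~\eqref{hbound}, applied in the theory at scale $\lambda$, gives $\|T^2P_\lambda\|\leq C_f\,n_\lambda^2$. Since the Fourier transform of $f$ decreases rapidly, a dyadic decomposition of the energy gives $\|T\Omega\|\leq C_f\,q_\lambda$.

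Lemma~\ref{trunclemma}, with $k=1$ and $M=C_fn_\lambda/\eta$, provides $B\in\afk(\lambda)$ with $\|(T-B)P_\lambda\|\leq\eta\,n_\lambda$ and $\|B\Omega\|\leq C_fq_\lambda$. We apply Eq.~\eqref{uninormal} to $B$, with $\eta^2/C_f$ in place of $\eta$, and obtain
\begin{equation}
  \|P_\lambda\psi P_\lambda\|\leq3\eta\,n_\lambda+C'_\eta\,q_\lambda .
\end{equation}
For $L\geq1$, one has $\|R_{L\lambda}^\ell R_\lambda^{-\ell}\|\leq1$ and $\|R_{L\lambda}^\ell(1-P_\lambda)R_\lambda^{-\ell}\|\leq(2/L)^\ell$. Hence $n_{L\lambda}\leq\|P_\lambda\psi P_\lambda\|+2(2/L)^\ell n_\lambda$. With $L=2^{\ell+2}$ and $6\eta=L^{1-\ell}$, this becomes
\begin{equation}
  n_{L\lambda}\leq L^{1-\ell}\,n_\lambda+C\,q_\lambda .
\end{equation}
We iterate this inequality toward smaller scales. Since $q_{\lambda/L^j}\leq L^{15j/4}q_\lambda$ and $\ell-1>15/4$, the resulting series converges. The remainder $L^{j(1-\ell)}n_{\lambda/L^j}$ tends to zero, because $n_\nu\leq\nu^{-2\ell_0}\|R^{\ell_0}\psi R^{\ell_0}\|$ and $\ell-1>2\ell_0$.
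\end{proof}

\begin{lemm} \label{wicklemma}
Let $\afk$ have a free scaling limit, and let $\lambda_j\searrow0$. Let $\psi^j$ be tuples, of a fixed length, of hermitian fields in $\PhiFH$ with $\sup_jn_{\lambda_j}(\psi^j)<\infty$. Then the Wightman functions of $\psi^j(\lambda_jx)$ form a bounded set. Their limit along $\ucal$ is given by a tuple of Wick polynomials in $\varphi$ and its derivatives.
\end{lemm}

\begin{proof}
Write $R_j=R_{\lambda_j}$ and $T_j(f)=\int f(x)\psi^j(\lambda_jx)\,d^4x$, for one component at a time. The bounds \eqref{hbound} hold for $T_j$ and $R_j$ uniformly in $j$, which proves the first claim.

The ultrapower of $\hcal$ along $\ucal$ contains $\hcal_0$, and bounded sequences of operators act on it. The sequence $(R_j)$ is an average of scaled time translations with an integrable weight, so it restricts on $\hcal_0$ to $R_0=(1+H_0)^{-1}$. Let $f$ be real, with compact support in $\ocal$. Lemma~\ref{trunclemma} gives self-adjoint $B_j\in\afk(\lambda_j\ocal)$ with $\|B_j\|\leq M$ and $\|(T_j(f)-B_j)R_j^{4\ell}\|\leq C/M$. Averaging over small scaled translations turns $(B_j)$ into an element of the scaling algebra, and increases this bound by an arbitrarily small amount. Hence $(T_j(f)R_j^{4\ell})$ leaves $\hcal_0$ invariant, and we denote its restriction by $\psi_0(f)R_0^{4\ell}$.

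The translation covariant field $\psi_0$ inherits polynomial energy bounds from Eq.~\eqref{hbound}, so it leaves $\mathcal{C}^\infty(\hcal_0)$ invariant. Since the vectors $T_j(f_1)\cdots T_j(f_n)\Omega$ have uniformly bounded energy moments, the Wightman functions of $\psi_0$ are the limits in question. On $\mathcal{C}^\infty(\hcal_0)$, the operator $\psi_0(f)$ is a strong limit of self-adjoint elements of $\afk_0(\ocal)$. Therefore $\psi_0$ is local relative to $\varphi$.

The remaining argument is Epstein's.\cite{Eps} The distribution $\omega([\varphi_{a_1}(x_1),[\ldots,[\varphi_{a_n}(x_n),\psi_0(0)]\ldots]])$ is symmetric in the pairs $(a_k,x_k)$. It solves the wave equation in each $x_k$, and vanishes if one $x_k$ is spacelike. Its Cauchy data are thus supported at the origin, so it is a finite sum of derivatives of products of commutator functions. Taking frequency parts, we see that the $n$-particle component of $\psi_0\Omega$ is a polynomial in the momenta, and is therefore created by a Wick polynomial $W^{(n)}$ of degree $n$. The components are orthogonal, and a nonzero $W^{(n)}$ has scaling dimension at least $n$. As the two-point function of $\psi_0$ is tempered, only finitely many $W^{(n)}$ are nonzero. The field $\psi_0-\sum_nW^{(n)}$ annihilates the vacuum and is local relative to $\varphi$, so it vanishes.
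\end{proof}

\begin{thm} \label{netthm}
Let $\afk$ be a uniformly normal net in $3+1$ dimensions that has a free scaling limit with $N$ components. Let $\phi_1,\ldots,\phi_N$ be scalar fields as in Sec.~\ref{setsect} whose anomalous dimension vanishes at short distances, i.e., $\epsilon(\tau)\to0$ as $\tau\to\infty$. Then, after a real linear change of basis, each $\phi_a$ is a free field.
\end{thm}

\begin{proof}
By Theorem~\ref{mainthm}, it suffices to show that $\phi$ is asymptotically free. We set
\begin{equation}
  \bar\epsilon(\tau)=\max_{\sigma\geq0}\,e^{-\sigma/2}\epsilon(\tau+\sigma).
\end{equation}
For small $\lambda$ and $\nu\leq\lambda$, Eq.~\eqref{ydot} gives $\|Y_\lambda Y_\nu^{-1}\|\leq(\lambda/\nu)^{1/4}$. Any scalar field with zero vacuum expectation value satisfies $\|P_\nu\psi\Omega\|^2\leq C\nu^{-2}\rho_\psi([0,1/\nu])$. Using Eq.~\eqref{epsdef}, we find
\begin{equation}
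  \|P_\nu\,\phi^\lambda_a(0)\,\Omega\|\leq C(\lambda/\nu)^{5/4}, \qquad
  \|P_\nu\,J^\lambda_a(0)\,\Omega\|\leq C(\lambda/\nu)^{13/4}\,\epsilon(-\log\nu).
\end{equation}
So $q_\lambda(\phi_a^\lambda(0))\leq C$ and $q_\lambda(J^\lambda_a(0))\leq C\bar\epsilon(\tau)$. By Lemmas~\ref{boundlemma} and \ref{wicklemma}, the Wightman functions of $(\phi^\lambda,J^\lambda/\bar\epsilon)$ form a bounded set, and every limit point is given by Wick polynomials.

Since $\epsilon\to0$, the limit of $\phi^\lambda$ has the same two-point function as $\varphi$. It is therefore linear in $\varphi$, with coefficients that are polynomials in the momentum. These polynomials are bounded on the light cone, hence constant there, and they form a real orthogonal matrix. After a rotation of $\varphi$, the limit thus has the form $(\varphi,W)$. Its Wightman functions are Lorentz invariant and $\varphi$ is cyclic, so $W\in\wcal$. If the limit is taken along $\tau_j$, then Eqs.~\eqref{Fdef} and \eqref{profile} show that
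\begin{equation} \label{limitprofile}
  \epsilon(\tau_j+\sigma)/\bar\epsilon(\tau_j)\to F_W(\sigma),
\end{equation}
locally uniformly in $\sigma$.

It remains to show that $\bar\epsilon/\epsilon$ is bounded for large $\tau$. Suppose that $\epsilon(\tau_j)/\bar\epsilon(\tau_j)\to0$ for some $\tau_j\to\infty$. Let the maximum defining $\bar\epsilon(\tau_j)$ be attained at $\sigma_j$, and set $\tau_j'=\tau_j+\sigma_j$. Then
\begin{equation}
  \epsilon(\tau_j'+\sigma)\leq e^{\sigma/2}\epsilon(\tau_j') \qquad (\sigma\geq-\sigma_j),
\end{equation}
and in particular $\bar\epsilon(\tau_j')=\epsilon(\tau_j')$. We pass to a subsequence along which the Wightman functions at $\tau'_j$ converge and $\sigma_j\to\sigma_*\in[0,\infty]$. By Eq.~\eqref{limitprofile}, the limit satisfies $\|W\|=1$.

If $\sigma_*$ is finite, then $F_W(-\sigma_*)=\lim\epsilon(\tau_j)/\epsilon(\tau_j')=0$, which forces $W=0$. If $\sigma_*=\infty$, then $F_W(\sigma)\leq e^{\sigma/2}$ for all real $\sigma$. The limit $\sigma\to\infty$ removes the components with $\Delta\geq4$, and the limit $\sigma\to-\infty$ removes those with $\Delta\leq3$, so again $W=0$. Both cases contradict $\|W\|=1$. Hence the $w_\lambda$ are bounded, and all their limit points lie in $\gcal$.
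\end{proof}

\section{Conclusions and outlook} \label{conclsect}

We have shown that a self-interaction of scalar fields in $3+1$ dimensions cannot die out at short distances. Locality alone determines the leading term in the flow of the couplings, and positivity of the energy fixes their sign. This turns the scalar case of the Coleman--Gross argument into a theorem. An asymptotically free model with negative coupling may well exist as a system of Euclidean correlation functions, but it cannot be continued to fields of a local net with positive energy.

Theorem~\ref{mainthm} and the lattice theorem of Ref.~\onlinecite{ADC} do not imply each other. The latter needs no hypothesis on the short distance behavior, but concerns one class of constructions. Ours covers every construction, and every number of components, but assumes weak coupling at short distances. We have not excluded a solution of Eq.~\eqref{fieldeq} that is strongly coupled at arbitrarily small scales, or one whose source involves further degrees of freedom at leading order. The second possibility is expected to occur in nonabelian gauge theories with scalar fields.

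It would be desirable to include fermions, and thereby to prove that asymptotic freedom requires gauge fields. The charges of Sec.~\ref{flowsect} have a fermionic analog. For a Yukawa coupling, however, the term that corresponds to Eq.~\eqref{betadef} vanishes in the free theory, and the flow is decided at third order in the sources. We have not carried out this analysis.

\end{document}
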